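\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[textwidth=13.5cm, textheight=21cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathsf A}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
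\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Evenness of equivariant complex bordism for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the evenness conjecture for the homotopical complex bordism ring $MU^G_*$ of a compact Lie group $G$ at every prime $p$ for which the maximal $p$--toral subgroups of $G$ are abelian. In particular it holds rationally for every $G$, and for connected $G$ it holds at all primes not dividing the order of the Weyl group. We also disprove it for large unitary and special unitary groups, by constructing classes of odd degree. For finite groups we obtain the corresponding results on geometric bordism.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\paragraph{\textbf{Calculating with $G$--spectra one block at a time}}
Algebraic models for rational $G$--spectra are built in order to calculate equivariant cohomology theories. K\c{e}dziorek \cite{Ked} constructs such a model over an exceptional subgroup $H$ of a compact Lie group $G$ in three moves: localize at an idempotent of the Burnside ring, restrict to the normalizer of $H$, and take fixed points. Here we carry out these moves $p$--locally and over all subgroups, and apply them to the universal complex oriented theory, tom Dieck's spectrum $MU_G$ \cite{tD70}.

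The basic question on $MU^G_*=\pi^G_*MU_G$ is the \emph{evenness conjecture}, which predicts that it is a free $MU_*$--module on generators of even degree. There is a parallel conjecture for the geometric bordism ring $\Omega^G_*$ of stably complex $G$--manifolds; see \cite{Com,Uri}. By \cite{Ked}, an exceptional subgroup $H$ contributes the summand $(\pi_*\Phi^HMU_G\otimes\bQ)^{N_GH/H}$ to $MU^G_*\otimes \bQ$, and this is even. This settles the rational question for finite groups. In positive dimension, subgroups with infinite Weyl group contribute classes of odd degree to the isotropy filtration, even rationally, and the problem is to decide whether they cancel.\\

\paragraph{\textbf{Main results}}
Let $T$ be a maximal torus of $G$ and put $w(G)=|N_GT/T|$. The preimage in $N_GT$ of a Sylow $p$--subgroup of $N_GT/T$ is a maximal $p$--toral subgroup of $G$. We call $G$ \emph{$p$--tame} if this subgroup is abelian. This holds whenever $p\nmid w(G)$. A finite group is $p$--tame when its Sylow $p$--subgroups are abelian.

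\begin{thm}\label{thm:A}
Suppose $G$ is a $p$--tame compact Lie group. Then $(MU^G_*)_{(p)}$ is a free $(MU_*)_{(p)}$--module on generators of even degree.
\end{thm}

For example, the conjecture holds at all odd primes for $O(2)$, $SO(3)$, $SU(2)$ and $Sp(2)$, at all $p>n$ for $U(n)$, and at all $p>7$ for $E_8$.

\begin{cor}\label{cor:all}
Suppose $G$ is any compact Lie group.
\begin{enumerate}
\item The ring $MU^G_*[1/w(G)]$ is concentrated in even degrees and flat over $MU_*$, and $MU^G_*\otimes\bQ$ is free over $MU_*\otimes\bQ$.
\item An element of $MU^G_*$ is torsion if and only if its geometric fixed points vanish at all closed subgroups of $G$.
\end{enumerate}
\end{cor}

Some primes have to be excluded, even for the best behaved connected groups.

\begin{thm}\label{thm:B}
Suppose $p$ is an odd prime. For all sufficiently large $n$, both $MU^{U(n)}_*$ and $MU^{SU(n)}_*$ contain an element of order $p$ in the odd degree $3-6p$.
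\end{thm}

For finite groups the arguments also apply to manifolds.

\begin{thm}\label{thm:C}
If $G$ is a finite group with abelian Sylow $p$--subgroups, then $(\Omega^G_*)_{(p)}$ is free over $(MU_*)_{(p)}$ on generators of even degree. If all Sylow subgroups of $G$ are abelian, the same is true integrally. On the other hand, for every odd prime $p$ there are a solvable group $\Gamma$ of order $8p^{12}$ and a closed stably complex $\Gamma$--manifold of dimension $6p+3$ which does not bound.
\end{thm}

Theorem \ref{thm:A} is proved by reduction to the known abelian case. Two things make the reduction possible. Multiplicative norms show that certain Euler classes are invertible modulo transfers. The half of Brauer's height zero conjecture proved by Kessar and Malle \cite{KM} shows that equivariant Grassmannians have complex cell structures after localization. The classes in Theorem \ref{thm:B} come from projective representations which obstruct such cell structures.

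We do not decide the conjecture for every group and prime. For instance $SU(2)$ at the prime $2$ is not covered, and we treat geometric bordism only for finite groups.\\

\paragraph{\textbf{Existing work}}
For abelian groups both conjectures are theorems, through work of Landweber, Stong, Ossa, L\"offler \cite{Lof} and Comeza\~na \cite{Com}; see the survey \cite{Uri}. This is an input to Hausmann's identification of $MU^G_*$ with the equivariant Lazard ring for abelian $G$ \cite{Hau}. Rowlett \cite{Row} proved the geometric conjecture for finite groups with cyclic Sylow subgroups, and Hu, Kriz and Lu \cite{HKL} calculated $MU^{\Sigma_3}_*$. Schwede \cite{SchChern} studied $MU^{U(n)}_*$ by means of Chern classes. We know of no earlier evenness theorem for non--abelian groups of positive dimension.

Both conjectures are known to fail for some finite $p$--groups. Samperton \cite{Sam} and \'Angel, Samperton, Segovia and Uribe \cite{ASSU} found torsion in $\Omega^G_2$ coming from Bogomolov multipliers, and S.~Kriz \cite{Kri} disproved the homotopical conjecture. Our counterexample does not use these results. However, the idea of detecting a free action by a cohomology class which vanishes on the singular set is the one behind \cite{Sam,ASSU}.

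Localization at primes of the Burnside ring goes back to Dress \cite{Dre} and tom Dieck \cite{tD79}; see also \cite{FO}. The rational blocks of a general compact Lie group are studied by Greenlees in \cite{Gre}. The norms we use are those of Greenlees and May \cite{GM}.\\

\paragraph{\textbf{Outline of the paper}}
Section \ref{sec:groups} contains the group theory. In Section \ref{sec:spectra} we recall $MU_G$ and reduce Theorem \ref{thm:A} to a single localization of the Burnside ring. Section \ref{sec:change} compares the bordism rings of different groups using restrictions, transfers and norms. The results stated above are proved in Section \ref{sec:main}.\\

\paragraph{\textbf{Notation}}
Subgroups are closed and representations are unitary. We write $G'$ for the commutator subgroup of $G$, $Z_G$ for the identity component of its centre, and $O^pG$ for its smallest open normal subgroup of $p$--power index. We put $\Lambda=(MU_*)_{(p)}$. The space of all finite dimensional complex subspaces of $W$ is denoted by $\Gr(W)=\coprod_j\Gr_j(W)$.

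\section{Subgroups and representations of a $p$--tame group}\label{sec:groups}

A group is \emph{$p$--toral} if it is an extension of a finite $p$--group by a torus. If such a group acts on a compact manifold, the manifold and its fixed set have the same Euler characteristic modulo $p$. If $P\leq G$ is the subgroup defined in the introduction, then $\chi(G/P)$ is prime to $p$, because $\chi(G/N_GT)=1$. So every $p$--toral subgroup of $G$ is subconjugate to $P$, and $G$ is $p$--tame if and only if all its $p$--toral subgroups are abelian.

We also use that $G/Z_G$ has finite centre and that $Z_G$ maps onto the identity component of $G/G'$. Both facts follow from complete reducibility of the adjoint representation.

\begin{lem}\label{lem:tame}
Suppose $G$ is $p$--tame and put $O=O^pG$.
\begin{enumerate}
\item Subgroups and quotients of $G$ are $p$--tame. In particular $G'\leq O$.
\item If $O\leq H\leq G$, then $O^pH=O$ and $Z_H=Z_G$.
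\end{enumerate}
\end{lem}
\begin{proof}
The claim on subgroups is clear. If $\bar P$ is the image of $P$ in a quotient $\bar G$, then $G/P$ fibres over $\bar G/\bar P$, so $\chi(\bar G/\bar P)$ is prime to $p$. Hence every $p$--toral subgroup of $\bar G$ is subconjugate to $\bar P$. Taking $\bar G=G/O$ shows that $G=OP$ and that $G/O$ is abelian.

The group $O^pO$ is characteristic in $O$, hence normal in $G$, hence equal to $O$. This gives $O^pH=O$. The torus $Z_O$ is normal in $G$, so it lies in $P$ and is centralized by $OP=G$. Since $O$ contains all connected subgroups of $G$, we get $Z_H\leq Z_O\leq Z_G\leq Z_H$.
\end{proof}

We recall some facts on the Burnside ring $\A(G)=\pi_0^G(S^0)$ from \cite[Chapter 5]{tD79} and \cite[Chapter V]{LMS}. It is countable, and it is additively generated by the classes $[G/H]$. Each subgroup $K$ gives a ring homomorphism $\phi_K:\A(G)\to\bZ$, the degree on geometric $K$--fixed points, with $\phi_K[G/H]=\chi((G/H)^K)$. These homomorphisms are jointly injective, and they take only finitely many values on each element. If $K$ is normal in $H$ and $H/K$ is $p$--toral, then $\phi_K\equiv\phi_H$ modulo $p$.

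\begin{defn}
The \emph{top block} $\cT(G)$ is the set of subgroups $K\leq G$ such that $\phi_K\equiv\phi_G$ modulo $p$.
\end{defn}

For any finite group $G$, the top block consists of the subgroups containing $O^pG$, by \cite{Dre}.

\begin{prop}\label{prop:block}
Suppose $G$ is $p$--tame. Then $\cT(G)=\{K\mid KZ_G\geq O^pG\}$.
\end{prop}
\begin{proof}
Put $O=O^pG$ and $Z=Z_G$. If $KZ\geq O$, then $K\trianglelefteq KZ\trianglelefteq G$ with $p$--toral quotients, so $K\in\cT(G)$. Conversely, if $K\in\cT(G)$, then inflation shows that $KZ/Z\in\cT(G/Z)$. We may therefore assume $Z=1$, and we must show that every member of $\cT(G)$ contains $O$.

Suppose not, and choose a counterexample $K$ of largest dimension. Then $O^pK$ is also a counterexample, so we may assume $K=O^pK$. Let $H/K$ be a maximal $p$--toral subgroup of $N_GK/K$. Then $H\in\cT(G)$, and $H/K$ is abelian by Lemma \ref{lem:tame}.

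If $H\geq O$, then $Z_H=1$ and so $H/H'$ is finite. Thus $H/K$ is a finite $p$--group and $K\geq O^pH=O$, a contradiction. So $H$ is another counterexample, and $\dim H=\dim K$. It follows that $N_GK/K$ is finite, with Sylow $p$--subgroup $H/K$. Moreover $K=O^pH$ is characteristic in $H$, so $N_GH\leq N_GK$. Therefore $\phi_H[G/H]=|N_GH/H|$ is prime to $p$, while $\phi_G[G/H]=0$. This contradicts $H\in\cT(G)$.
\end{proof}

For the next result we need the theorem of Kessar and Malle \cite{KM}: if an irreducible character $\chi$ of a finite group $G$ lies in a $p$--block with abelian defect group $\Delta$, then $\chi(1)_p=|G:\Delta|_p$. Here $n_p$ denotes the $p$--part of $n$.

\begin{prop}\label{prop:multfree}
Suppose $G$ is $p$--tame and $O$ is an open normal subgroup of $p$--power index. Then every irreducible representation $V$ of $G$ is multiplicity free as a representation of $O$.
\end{prop}
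\begin{proof}
Suppose first that $G$ is finite. Let $\chi$ be the character of $V$ and let $\theta$ be a constituent of $\chi|_O$, of multiplicity $m$. By the Clifford correspondence we may replace $G$ by the stabilizer of $\theta$. Then $\chi(1)=m\theta(1)$, and $m$ divides $|G:O|$, so it is a power of $p$.

The block $b$ of $\theta$ is $G$--invariant. As $G/O$ is a $p$--group, the block of $\chi$ is the only one covering $b$. If $\Delta$ is its defect group, then $\Delta O=G$ and $\Delta\cap O$ is a defect group of $b$; see \cite[Chapter 9]{Nav}. Since $\Delta$ is abelian,
\[
\chi(1)_p=|G:\Delta|_p=|O:\Delta\cap O|_p\leq\theta(1)_p .
\]
Hence $m=1$.

In general we must show that $\End_O(V)$ is commutative. Let $\mathfrak n$ be the sum of the positive root spaces for a maximal torus $T$, and let $\tilde T\leq N_GT$ be the stabilizer of $\mathfrak n$. Then $\tilde T$ is an extension of $\pi_0G$ by $T$. By highest weight theory, a $\tilde T$--stable subspace $W\subseteq V^{\mathfrak n}$ generates a $G$--subrepresentation of $V$ whose $\mathfrak n$--invariants are $W$. So $V^{\mathfrak n}$ is irreducible for $\tilde T$ and generates $V$ under the identity component of $G$.

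The class of the extension $\tilde T$ has finite order, so there is a finite subgroup $F_0\leq \tilde T$ mapping onto $\pi_0G$. The finite groups $F_0\cdot T[k!]$ increase with $k$ and have dense union in $\tilde T$. Hence one of them, say $F$, acts irreducibly on $V^{\mathfrak n}$. Restriction embeds $\End_O(V)$ in $\End_{F\cap O}(V^{\mathfrak n})$, which is commutative by the finite case.
\end{proof}

\section{The spectrum $MU_G$, localization and splitting}\label{sec:spectra}

Let $\cU$ be a complete complex $G$--universe. The value of $MU_G$ on a representation $V$ is the Thom space of the tautological bundle over $\Gr_{\dim V}(V\oplus\cU)$. Its restriction to a subgroup $H$ is $MU_H$. It is a sequential colimit of finite $G$--spectra, so $MU^G_*$ is countable. There are Thom isomorphisms $MU_G\wedge S^V\simeq\Sigma^{2\dim V}MU_G$ and Euler classes $e(V)\in MU^G_{-2\dim V}$, and inverting $e(V)$ amounts to smashing with $S^{\infty V}$. We use the abelian case of the conjectures in the following form.

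\begin{thm}[{\cite{Lof}, \cite[Section 5]{Com}}]\label{thm:abelian}
Suppose $C$ is a compact abelian Lie group and $U$ is a complex representation of $C$. Then $MU^C_*$ and $\widetilde\Omega^C_*(S^U)$ are free $MU_*$--modules on generators of even degree.
\end{thm}

Next we recall the standard description of geometric fixed points. Let $N$ be normal in $G$, and write $V=V^N\oplus V_N$ for a representation or universe $V$. Put
\[
Y(N)=\colim_{V\subset\,\cU_N}\Gr(V\oplus\cU_N),
\]
where $V\subset V\oplus V'$ induces $L\mapsto L\oplus V'$. This is the disjoint union of $G$--spaces $Y_j(N)$, indexed by $j=\dim L-\dim V\in\bZ$. An $N$--invariant subspace $L$ is the sum of $L^N$ and $L_N$, and only $L^N$ contributes to the fixed points of the Thom space. So
\[
MU_G(V)^N=\bigvee_j \operatorname{Th}\bigl(\Gr_{\dim V^N-j}(V^N\oplus\cU^N)\bigr)\wedge\Gr_{\dim V_N+j}(V_N\oplus\cU_N)^N_+ .
\]
Passing to the colimit gives an equivalence of $G/N$--spectra
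\begin{equation}\label{eq:phi}
\Phi^NMU_G\simeq\bigvee_{j\in\bZ}\Sigma^{-2j}MU_{G/N}\wedge Y_j(N)^N_+ .
\end{equation}
It respects the action of $MU_*$, which is by Whitney sum in the first factor. Inflation from $G/N$ followed by $\Phi^N$ is induced by the inclusion of the point $0\in Y_0(N)$.

\begin{defn}
For a $G$--spectrum $X$, let $L_GX$ be obtained by inverting all $x\in\A(G)$ with $p\nmid\phi_G(x)$. We put $R_G=\pi^G_*(L_GMU_G)$.
\end{defn}

The spectrum $\Phi^KL_GS^0$ is the $p$--local sphere for $K\in\cT(G)$. For other $K$ it vanishes, since there is then an element $x$ with $\phi_K(x)=0$ and $p\nmid\phi_G(x)$. Two localizations of the sphere with the same geometric fixed points agree, because both map by equivalences to their smash product.

\begin{lem}\label{lem:compare}
Suppose $G$ is $p$--tame and put $C=G/G'$.
\begin{enumerate}
\item If $O^pG\leq H\leq G$, then $L_GS^0$ restricts to $L_HS^0$.
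\item $\Phi^{G'}L_GS^0\simeq L_CS^0$, and this is a wedge summand of the $p$--local sphere $C$--spectrum.
\end{enumerate}
\end{lem}
\begin{proof}
We compare geometric fixed points using Proposition \ref{prop:block}. Part (1) follows from Lemma \ref{lem:tame}(2). The images of $O^pG\geq G'$ and of $Z_G$ in $C$ are $O^pC$ and the identity component of $C$. This gives the equivalence in (2), and shows that $L_CS^0$ is inflated from $L_{\pi_0C}S^0$. For a finite group this localization is given by an idempotent of the $p$--local Burnside ring.
\end{proof}

In general $L_G$ is not given by one idempotent, but a sequence of them suffices.

\begin{prop}\label{prop:split}
For any compact Lie group $G$ there is an exact sequence of $\Lambda$--modules
\[
0\lra\bigoplus_{i\geq0}M_i\lra (MU^G_*)_{(p)}\lra R_G\lra0,
\]
in which each $M_i$ is a retract of a finite sum of modules $(MU^H_*)_{(p)}$ with $H\neq G$.
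\end{prop}
\begin{proof}
Suppose $p\nmid\phi_G(x)$. Let $u(t)$ and $v(t)$ be the products of the factors $t-a$, where $a$ runs over those values $\phi_K(x)$ which are prime to $p$ and divisible by $p$ respectively. Then $u(x)v(x)=0$, and $u$ and $v$ generate the unit ideal of $\bZ_{(p)}[t]$. So there is an idempotent $\epsilon_x\in\A(G)_{(p)}$ with $u(x)\epsilon_x=0=v(x)(1-\epsilon_x)$. We have $\phi_G(\epsilon_x)=1$, and $x$ is invertible in $\epsilon_x\A(G)_{(p)}$ because $u(0)$ is a unit.

Enumerate these elements as $x_1,x_2,\dots$ and put $\epsilon_i=\epsilon_{x_1}\cdots\epsilon_{x_i}$, with $\epsilon_0=1$. Writing $M=(MU^G_*)_{(p)}$, we have $R_G=\colim\epsilon_iM$. This gives the sequence, with $M_i=(\epsilon_i-\epsilon_{i+1})M$. Since $\phi_G(\epsilon_i-\epsilon_{i+1})=0$, this idempotent is a finite combination of classes $[G/H]$ with $H\neq G$. The class $[G/H]$ acts as $\tr_H^G\res^G_H$, so the identity of $M_i$ factors through a finite sum of the required form.
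\end{proof}

We call a graded $\Lambda$--module \emph{even projective} if it is projective and concentrated in even degrees. A monomorphism is \emph{pure} if it remains injective after tensoring with any module.

\begin{lem}\label{lem:algebra}
Even projective modules are closed under sums, retracts, extensions and countably generated pure submodules. They are free on generators of even degree.
\end{lem}
\begin{proof}
The first three closure properties are clear. A pure submodule of a projective module is flat and Mittag--Leffler, and a countably generated flat Mittag--Leffler module is projective \cite[Part II, Section 2]{RG}. A graded module which is projective after forgetting the grading is projective. Finally, $\Lambda$ has a unique maximal homogeneous ideal, so projective graded modules are free, by the graded form of Kaplansky's theorem \cite{Kap}.
\end{proof}

\section{Change--of--group maps and Euler classes}\label{sec:change}

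Until the end of the proof of Theorem \ref{thm:pure}, suppose that $G$ is $p$--tame, and put $O=O^pG$, $Z=Z_G$ and $C=G/G'$.

We would like to calculate $R_G$ by taking $G'$--fixed points. This loses information, since members of $\cT(G)$ need not contain $G'$. An example is a diagonal subgroup of order $3$ in $S^1\times\Sigma_3$, for $p=2$. We will show that what is lost is detected on proper subgroups.

Let $\cS\subset R_G$ be the multiplicative set generated by the classes $e(\Ind_O^G\chi)$, where $\chi:O\to S^1$ runs over the homomorphisms which are not invariant under conjugation by $G$.

\begin{lem}\label{lem:invert}
There is an isomorphism $\cS^{-1}R_G\cong\pi^C_*(L_C\Phi^{G'}MU_G)$.
\end{lem}
\begin{proof}
Inverting $\cS$ amounts to smashing with the infinite representation sphere $S^{\infty}$ built from the representations $\Ind_O^G\chi$. A character of $O$ which is trivial on $G'$ is $G$--invariant. So these representations have no non--zero $G'$--fixed vectors, and $(S^\infty)^K=S^0$ for $K\geq G'$.

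Suppose that $K\in\cT(G)$ does not contain $G'$, and put $K_0=K\cap O$. By Proposition \ref{prop:block} we have $K_0Z=O$, so $K_0$ is normal in $O$ and $O/K_0$ is a torus. If all characters of $O/K_0$ were $G$--invariant, then $K_0$ would be normal in $G$. The quotient $G/K_0$ would be $p$--toral, hence abelian, which contradicts $K\not\geq G'$. So some non--invariant $\chi$ is trivial on $K_0$. The restriction of $\Ind_O^G\chi$ to $K$ then contains the permutation representation on $K/K_0$, and $(S^\infty)^K$ is contractible.

Thus, after applying $L_G$, smashing with $S^\infty$ is the same as smashing with $\widetilde E\cF$, where $\cF$ is the family of subgroups not containing $G'$. Now use the identification $\pi^G_*(\widetilde E\cF\wedge X)=\pi_*^C\Phi^{G'}X$ and Lemma \ref{lem:compare}(2).
\end{proof}

By Lemma \ref{lem:compare}(1) there are restrictions and transfers between $R_G$ and $R_H$ for $O\leq H\leq G$. Let $\mathfrak t\subseteq R_G$ be the sum of the images of the transfers from those $H$ which are proper. It is an ideal.

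\begin{lem}\label{lem:norm}
Every element of $\cS$ is invertible in $R_G/\mathfrak t$.
\end{lem}
\begin{proof}
Suppose $\chi$ is a character of $O$ with a $G$--conjugate $\psi\neq\chi$.

The Gysin sequences for $1\leq S^1\leq S^1\times S^1$ are split by inflation. They show that the kernel of $MU^{S^1\times S^1}_*\to MU_*$ is generated by the Euler classes of the two projections $z_1,z_2$. This kernel contains $e(z_1z_2^{-1})$. Pulling back along $(\chi,\psi)$ we find $a,b\in MU^O_0$ with
\[
e(\chi\psi^{-1})=a\,e(\chi)+b\,e(\psi).
\]
We apply the norm $\Nm:MU^O_{2k}\to MU^G_{2k|G:O|}$ of \cite{GM}; see also \cite[Chapters 5 and 6]{Sch}. It is multiplicative and sends $e(V)$ to $e(\Ind_O^GV)$. The element $\Nm(x+y)$ is a sum indexed by the $G$--orbits of subsets of $G/O$, in which each term is a transfer from the stabilizer of the subset. These stabilizers contain $O$, and only the empty and the full subset are $G$--invariant. So $\Nm$ is additive modulo $\mathfrak t$. As $\Ind_O^G\psi\cong\Ind_O^G\chi$, we obtain
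\[
e\bigl(\Ind_O^G(\chi\psi^{-1})\bigr)\equiv(\Nm a+\Nm b)\,e(\Ind_O^G\chi)\pmod{\mathfrak t}.
\]

The character $\chi\psi^{-1}$ is non--trivial, and it is trivial on the central subgroup $Z$. So $W=\Ind_O^G(\chi\psi^{-1})$ satisfies $W^K=W^{KZ}\subseteq W^O=0$ for all $K\in\cT(G)$. Therefore $S^0\to S^W$ becomes an equivalence after applying $L_G$, and $e(W)$ is a unit in $R_G$.
\end{proof}

\begin{thm}\label{thm:pure}
Suppose $G$ is $p$--tame. Geometric fixed points and restrictions give a pure monomorphism of $\Lambda$--modules
\[
R_G\lra\pi^C_*(L_C\Phi^{G'}MU_G)\ \oplus\bigoplus_{O\leq H<G}R_H .
\]
\end{thm}
\begin{proof}
Let $M$ be a $\Lambda$--module and suppose $x\in R_G\otimes_\Lambda M$ maps to zero. By Lemma \ref{lem:invert}, $x$ is killed by some $s\in\cS$. Multiplication by $\tr_H^G(a)$ is the composite of the $\Lambda$--linear maps $\res^G_H$, multiplication by $a$, and $\tr_H^G$. So $x$ is also killed by $\mathfrak t$. By Lemma \ref{lem:norm}, $s$ and $\mathfrak t$ generate the unit ideal, and $x=0$.
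\end{proof}

Our second comparison goes in the other direction. As in \cite{Ked}, we restrict to a normalizer and then take fixed points, but we choose the subgroup so that no localization is needed.

\begin{thm}\label{thm:retract}
Suppose $\Gamma$ is a finite group and $G$ is $U(n)$ or $SU(n)$. If $n$ is sufficiently large, then $MU^\Gamma_*$ is a direct summand of $MU^G_*$.
\end{thm}
\begin{proof}
By Frucht's theorem \cite{Fru}, $\Gamma$ is the automorphism group of a finite simple graph, say with vertex set $I$ and edge set $J$. Suppose $m=n-2|I|-4|J|\geq3$. Embed $Q=SU(2)^I\times SU(m)$ in $G$ by the representation
\[
\bigoplus_{i\in I}U_i\ \oplus\bigoplus_{\{i,j\}\in J}U_i\otimes U_j\ \oplus\ \bC^m,
\]
where $U_i$ is the standard representation of the $i$th factor. Put $N=N_GQ$.

The representation is multiplicity free, so the centralizer of $Q$ is abelian. Hence $Q$ is the commutator subgroup of the identity component of $N$. It follows that $Q$ is its only conjugate contained in $N$, so $(G/N)^Q$ is a point.

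The group $N$ permutes the factors $SU(2)$ and preserves the set of edges. This gives a homomorphism $\varepsilon:N\to N/Q\to\Gamma$. It has a section: let $\Gamma$ permute the summands and the tensor factors, and correct the determinant in the first coordinate of $\bC^m$. Consider the composite
\[
MU^\Gamma_*\xrightarrow{\tr_N^G\varepsilon^*}MU^G_*\xrightarrow{\Phi^Q\res^G_N}\pi_*^{N/Q}\Phi^QMU_N\lra MU^{N/Q}_*\xrightarrow{\res}MU^\Gamma_* .
\]
The third map projects to the summand $j=0$ of \eqref{eq:phi} and collapses $Y_0(Q)^Q$ to a point.

The transfer $S^0\to\Sigma^\infty G/N_+$ is defined by duality and the diagonal, both of which $\Phi^Q$ preserves. So $\Phi^Q$ takes it to the transfer of the point $(G/N)^Q$, which is the identity. Thus $\Phi^Q\res^G_N\tr_N^G(x)=\Phi^Q(x)$ for $x\in MU^N_*$. By the description of inflation after \eqref{eq:phi}, the composite is the identity.
\end{proof}

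\section{The evenness conjecture for a compact Lie group}\label{sec:main}

The plan for Theorem \ref{thm:A} is the following. Proposition \ref{prop:split} reduces it to the top block. Theorem \ref{thm:pure} reduces the top block to the geometric fixed points of $G'$. By \eqref{eq:phi}, these are given by the $G/G'$--equivariant bordism of a Grassmannian. It remains to decompose this Grassmannian into cells.

\subsection{Grassmannians in the top block}

\begin{prop}\label{prop:cells}
Suppose $G$ is $p$--tame and put $O=O^pG$. Let $h_*$ be a reduced $G$--homology theory with values in graded $\Lambda$--modules such that
\begin{enumerate}
\item $h_*$ inverts maps which are equivalences on $K$--fixed points for all $K\in\cT(G)$;
\item $h_*(G_+\wedge_HS^U)$ is even projective for all $O\leq H\leq G$ and all complex representations $U$ of $H$.
\end{enumerate}
Let $Y$ be a sequential colimit of Grassmannians of finite dimensional representations along maps $\Gr(W)\to\Gr(W\oplus V)$, each of the form $L\mapsto L$ or $L\mapsto L\oplus V$. Then $h_*(Y_+)$ is even projective.
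\end{prop}
\begin{proof}
By refining the sequence we may assume that each $V$ is irreducible. On $\Gr(W\oplus V)$ consider the invariant function $f(L)=\operatorname{trace}(\mathrm{pr}_L\mathrm{pr}_V)$, where $\mathrm{pr}$ denotes orthogonal projection. This is the moment map for scalar multiplication on $V$. So it is a Morse--Bott function, with critical set $\Gr(W)\times\Gr_j(V)$ at level $j$, and its positive and negative normal bundles are complex $G$--bundles.

By equivariant Morse theory \cite{Was}, $\Gr(W\oplus V)$ is therefore built from the minimum set of $f$ by a finite filtration, whose quotients are Thom spaces of complex bundles over the spaces $\Gr(W)\times\Gr_j(V)$. The same holds for $-f$. The two minimum sets are the images of the two maps in the statement.

By Proposition \ref{prop:multfree}, $V$ has only finitely many $O$--invariant subspaces. So $\Gr_j(V)^O$ is a finite $G/O$--set. The group $Z_G$ acts on $V$ by scalars, and hence trivially on $\Gr_j(V)$. By Proposition \ref{prop:block}, every point of $\Gr_j(V)$ fixed by a member of $\cT(G)$ lies in $\Gr_j(V)^O$. By (1) we may thus replace $\Gr_j(V)$ by this finite set in calculating the homology of the filtration quotients.

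We claim that $h_*(G_+\wedge_H\Gr(W)^\xi)$ is even projective for every representation $W$ of $G$, every $O\leq H\leq G$ and every complex $H$--bundle $\xi$ over $\Gr(W)$. For $W=0$ this is (2). Suppose it holds for $W$. The filtration above induces one on $G_+\wedge_H\Gr(W\oplus V)^\xi$. After the replacement just described, its quotients are finite wedges of spaces $G_+\wedge_{H_1}\Gr(W)^{\xi_1}$, with $O\leq H_1\leq H$ and $\xi_1$ complex. Their homology is even projective, so the long exact sequences are short exact. The claim follows by induction.

The same filtrations now show that both maps $\Gr(W)\to\Gr(W\oplus V)$ induce monomorphisms on $h_*$ with even projective cokernel. So $h_*(Y_+)$ is a direct sum of even projective modules.
\end{proof}

\subsection{Tame groups}

\begin{prop}\label{prop:top}
Suppose $G$ is $p$--tame. Then $R_G$ is even projective.
\end{prop}
\begin{proof}
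Put $C=G/G'$ and $h_*(X)=\pi^C_*(L_CMU_C\wedge X^{G'})$. By Lemma \ref{lem:compare}(2), this theory satisfies condition (1) of Proposition \ref{prop:cells}. Suppose $O^pG\leq H\leq G$. Then $H$ has finite index and contains $G'$. By the same lemma and the Wirthm\"uller and Thom isomorphisms, $h_*(G_+\wedge_HS^U)$ is a summand of an even shift of $(MU^{H/G'}_*)_{(p)}$. So condition (2) holds by Theorem \ref{thm:abelian}.

Applying Proposition \ref{prop:cells} to $Y(G')$ and using \eqref{eq:phi}, we see that $\pi^C_*(L_C\Phi^{G'}MU_G)$ is even projective. By induction on $|G:O^pG|$, so are the modules $R_H$ for $O^pG\leq H<G$. Since $R_G$ is countable, Theorem \ref{thm:pure} and Lemma \ref{lem:algebra} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We use induction on the pair $(\dim G,|\pi_0G|)$, ordered lexicographically. Proper subgroups of $G$ are $p$--tame, so the modules $M_i$ of Proposition \ref{prop:split} are even projective. So is $R_G$, by Proposition \ref{prop:top}. Now apply Lemma \ref{lem:algebra}.
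\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Part (1) follows by applying Theorem \ref{thm:A} at all primes not dividing $w(G)$.

By \eqref{eq:phi} with $N=G=H$, each $\pi_*\Phi^HMU_H$ is a sum of shifts of the $MU$--homology of weak products of copies of $BU$. So it is torsion free, which gives one direction of (2).

Conversely, suppose all geometric fixed points of $x$ vanish, and choose $p\nmid w(G)$. It is enough to show that $x$ vanishes $p$--locally. By induction its restrictions to proper subgroups are torsion, so they vanish $p$--locally by Theorem \ref{thm:A}. Hence $x$ is killed by the idempotents $\epsilon_i-\epsilon_{i+1}$ in the proof of Proposition \ref{prop:split}, and we need only show that it vanishes in $R_G$.

As $O^pG=G$, each proper member of $\cT(G)$ is normal with quotient a torus. So it lies in the kernel of a surjection $\chi:G\to S^1$. Inverting the Euler classes of all such $\chi$ therefore turns $R_G$ into $(\pi_*\Phi^GMU_G)_{(p)}$. By the Gysin sequence, the kernel of $e(\chi)$ on $MU^G_k$ is a quotient of $MU^{\ker\chi}_{k-1}$. By Theorem \ref{thm:A} one of these two groups vanishes $p$--locally. So $e(\chi)$ is not a zero divisor, and $R_G$ embeds in $(\pi_*\Phi^GMU_G)_{(p)}$.
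\end{proof}

\subsection{Unitary groups}\label{sec:unitary}

Let $p$ be odd. We first construct a finite group for which the conclusion of Proposition \ref{prop:multfree} fails badly.

Let $E\leq U(p)$ be the Heisenberg group of order $p^3$ and exponent $p$, acting on the functions on $\bZ/p$. Its centre is the group $\mu_p$ of scalars, and $E/\mu_p=(\bZ/p)^2$. Let $Q_0\leq U(p)$ be generated by $E$ and the involution $f(x)\mapsto f(-x)$. The involution acts by $-1$ on $E/\mu_p$, so $O^pQ_0=Q_0$. Put $Q=Q_0^3$, and let $U_1,U_2,U_3$ be its three tautological representations.

Let $D=(\bZ/p)^3$, embedded in $(E/\mu_p)^3$ by its three projections to coordinate planes. Let $\tilde D\leq E^3$ be its preimage, with tautological representations $V_1,V_2,V_3$. Define $\Gamma$ to be the group generated by the commuting actions of $Q$ and $\tilde D$ on $\bigoplus_iU_i\otimes V_i$. Then
\[
Q\cap\tilde D=\mu_p^3,\qquad \Gamma/Q=D,\qquad O^p\Gamma=Q,\qquad |\Gamma|=8p^{12},
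\]
and $\Gamma$ is solvable.

Form the $\Gamma$--space $Y(Q)$. Let $X\subseteq Y_{3p}(Q)^Q$ consist of those $Q$--invariant subspaces $L\subset V\oplus\cU_Q$ for which $L-V=U_1+U_2+U_3$ as a virtual representation of $Q$. This is an open and closed $D$--subspace of $Y_{3p}(Q)^Q$.

\begin{lem}\label{lem:singular}
Suppose $1\neq c\in D$, and suppose $g\in D$ preserves a path component of $X^c$. Then $g\in\langle c\rangle$.
\end{lem}
\begin{proof}
Choose lifts $\tilde c,\tilde g\in\tilde D$. If $g\notin\langle c\rangle$, then $g$ and $c$ have independent images in one of the coordinate planes. So for some $i$ the $i$th coordinate $\zeta$ of $[\tilde g,\tilde c]\in\mu_p^3$ is non--trivial.

For $L\in X^c$, let $\tau(L)$ be the trace of $\tilde c$ on $\Hom_Q(U_i,L)-\Hom_Q(U_i,V)$. This is a locally constant function of $L$. The virtual dimension is $1$ and $\tilde c$ has order $p$, so $\tau(L)\equiv1$ modulo $1-\zeta$ in $\bZ[\zeta]$. In particular $\tau(L)\neq0$. The group $\mu_p^3$ acts on these Hom spaces through its $i$th coordinate. Hence $\tau(gL)=\zeta^{\pm1}\tau(L)\neq\tau(L)$.
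\end{proof}

Let $D$ act freely on the torus $T^3$ by translations. There is a $(\bZ/p)^2$--map $T^2\to\bP(\bC^p)$, since the source is a free $2$--dimensional complex and the target is simply connected. Composing with the three projections $T^3\to T^2$ gives a $D$--map
\begin{equation}\label{eq:torus}
T^3\lra\bP(V_1)\times\bP(V_2)\times\bP(V_3)\lra X,
\end{equation}
where the second map sends $(\ell_1,\ell_2,\ell_3)$ to $\bigoplus_iU_i\otimes\ell_i\subset\cU_Q$. With its invariant framing, $T^3$ defines a class $\alpha\in MU^D_3(X)$.

\begin{lem}\label{lem:nonzero}
The class $\alpha$ is non--zero after localization at $p$.
\end{lem}
\begin{proof}
Let $X^s\subseteq X$ be the set of points with non--trivial stabilizer. By Lemma \ref{lem:singular}, $X^s$ is the disjoint union of the fixed sets of the subgroups of order $p$, and each of its components has a stabilizer of order $p$. So on each component of the Borel construction $X^s_{hD}$, the map to $BD$ factors through the classifying space of a cyclic subgroup.

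Let $x_1,x_2,x_3$ be the standard basis of $H^1(BD;\bF_p)$. As $p$ is odd, $x_1x_2x_3$ vanishes on cyclic subgroups. Its pullback to $X_{hD}$ therefore lifts to a class $y\in H^3(X_{hD},X^s_{hD};\bF_p)$. The pair $(X,X^s)$ is relatively free, so the Adams isomorphism gives a homomorphism
\[
MU_3^D(X)\lra MU_3^D(X,X^s)\cong MU_3(X_{hD},X^s_{hD})\xrightarrow{\ y\ }\bF_p .
\]
It sends $\alpha$ to the value of $x_1x_2x_3$ on the fundamental class of the torus $T^3/D$. This value is $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Since $\Gamma$ is finite, $\cT(\Gamma)$ consists of the subgroups containing $Q$, and $L_\Gamma$ is given by an idempotent. So $R_\Gamma=(\pi^D_*\Phi^QMU_\Gamma)_{(p)}$ is a summand of $(MU^\Gamma_*)_{(p)}$. By \eqref{eq:phi}, it has $MU^D_3(X)_{(p)}$ as a summand in degree $3-6p$. This is non--zero by Lemma \ref{lem:nonzero}, and it is torsion by Corollary \ref{cor:all}(1). So $MU^\Gamma_{3-6p}$ contains an element of order $p$. Now apply Theorem \ref{thm:retract}.
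\end{proof}

\subsection{Finite $G$}

For finite $G$, let $\Omega^G_*(-)$ be the bordism theory of $G$--manifolds $M$ with an invariant complex structure on $TM\oplus\mathbb R^k$, where $G$ acts trivially on $\mathbb R^k$. The Burnside ring acts by products with finite $G$--sets.

\begin{lem}\label{lem:geometric}
Suppose $G$ is any finite group. Put $O=O^pG$, and let $\epsilon\in\A(G)_{(p)}$ be the idempotent supported on the subgroups containing $O$. Then
\[
\epsilon\,(\Omega^G_*)_{(p)}\cong\bigoplus_{j\geq0}\Omega^{G/O}_{*-2j}\bigl(\Gr_j(\cU_O)^O\bigr)_{(p)},
\]
and $(1-\epsilon)(\Omega^G_*)_{(p)}$ is a retract of a sum of modules $(\Omega^H_*)_{(p)}$ with $H\neq G$.
\end{lem}
\begin{proof}
Let $\cF$ be the family of subgroups not containing $O$. The element $1-\epsilon$ is a combination of classes $[G/H]$ with $H\in\cF$. This proves the second statement, and it shows that $\epsilon$ acts as the identity on $\widetilde\Omega^G_*(\widetilde E\cF)_{(p)}$. As $\epsilon$ restricts to zero on every member of $\cF$, induction over cells shows that it annihilates $\Omega^G_*(E\cF)_{(p)}$. Hence $\epsilon(\Omega^G_*)_{(p)}\cong\widetilde\Omega^G_*(\widetilde E\cF)_{(p)}$.

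The last group is the $p$--local bordism group of manifolds with no $O$--fixed points on the boundary. The usual Conner--Floyd argument identifies it with the right hand side: it sends $M$ to the $G/O$--manifold $M^O$ together with its normal bundle, and the inverse takes the disc bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose $G$ has abelian Sylow $p$--subgroups. Then $G/O$ is abelian, so by Theorem \ref{thm:abelian} the theory $h_*(X)=\widetilde\Omega^{G/O}_*(X^O)_{(p)}$ satisfies the conditions of Proposition \ref{prop:cells}. Apply that proposition to $\Gr(\cU_O)$. Lemma \ref{lem:geometric} and induction on $|G|$ show that $(\Omega^G_*)_{(p)}$ is even projective, and hence free.

Suppose this holds for all $p$. The isotropy filtration shows that $\Omega^G_*$ is finitely generated in each degree. So $\Omega^G_*\otimes_{MU_*}\bZ$ is free abelian and even. A lift of a homogeneous basis is an $MU_*$--basis of $\Omega^G_*$, because it is one after localization at each prime.

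Finally, take the group $\Gamma$ of Section \ref{sec:unitary}. The map \eqref{eq:torus} factors through $\Gr_{3p}(\cU_Q)^Q$, so it defines a class in $\Omega^D_3(\Gr_{3p}(\cU_Q)^Q)_{(p)}$. Its image in the $MU^D$--homology of $Y_{3p}(Q)^Q$ is $\alpha$, so it is non--zero by Lemma \ref{lem:nonzero}. By Lemma \ref{lem:geometric}, $\Omega^\Gamma_{6p+3}\neq0$.
\end{proof}

\end{document}
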